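\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bX}{\mathbb X}
\newcommand{\br}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Nodal domains of Maass forms on compact arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact congruence surface with a reflective symmetry, every even Hecke--Maass form of large eigenvalue $\lambda$ has $\gg\lambda^{4/13-\eps}$ nodal domains preserved by the reflection. The bound is unconditional. Ghosh, Reznikov and Sarnak obtained the exponent $1/27$ under the Lindel\"of Hypothesis. The proof combines an uncertainty principle for nonlinear phases with a non-concentration theorem, which comes from the positivity of the Hecke operators and the large sieve.
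\end{abstract}
\maketitle

\section{Introduction}

Ghosh, Reznikov and Sarnak \cite{GRS1,GRS2} showed that on an arithmetic surface with a reflective symmetry, the number of nodal domains of a Hecke--Maass form grows at least like a power of the eigenvalue, provided that the Lindel\"of Hypothesis holds. For compact surfaces we remove that hypothesis and raise the exponent of \cite[Theorem 1.4]{GRS2} from $\frac1{27}$ to $\frac4{13}$.

Let $\bX=\Gamma\backslash\mathbb H$ be a hyperbolic surface of finite area. Throughout, $\phi$ is a real, $L^2$-normalized eigenfunction of the Laplacian $\Delta$ with large eigenvalue $\lambda=\frac14+t^2$. On a congruence surface we call $\phi$ a Hecke--Maass form if it is also an eigenfunction of the Hecke operators away from the level. Suppose that $\sigma$ is an involution of $\bX$ induced by a reflection of $\mathbb H$, with fixed set $\Sigma$, and that $\phi$ is $\sigma$-even. A nodal domain is \emph{inert} if $\sigma$ preserves it. Let $N_{\rm in}(\phi)$ count the inert domains and $n_\phi$ the sign changes of $\phi$ along $\Sigma$. For $\bX$ compact, \cite[Theorem 1.1]{GRS2} states that
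\begin{equation}\label{top}
N_{\rm in}(\phi)\ge\tfrac12n_\phi-\operatorname{genus}(\bX)+1 .
\end{equation}
To bound $n_\phi$ from below we show that a definite amount of the mass of $\phi|_\Sigma$ lies within a few wavelengths of the sign changes, and that this much mass cannot be carried by few intervals of that size.

We now state the results in the order in which they are proved. Given a geodesic $\ell$, conjugate $\Gamma$ so that $\ell$ lifts to the imaginary axis, and put $f(x)=\phi(ie^x)$. Fix $0\le\chi\in C_c^\infty(\br)$ and a real even $m\in C_c^\infty(-1,1)$. With $D=-i\partial_x$, set
\[
F=m(D/t)(\chi f).
\]
This is the restriction of $\phi$ with the waves tangent to $\ell$ filtered out. All subsets of $\br$ below lie in a fixed bounded interval. In Section 2 we deduce the following from quantum unique ergodicity (QUE) on the unit cotangent bundle.

\begin{theorem}\label{mass}
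Let $\beta\subset\Sigma$ be a segment of a geodesic $\ell$, and let $\phi$ run through $\sigma$-even eigenfunctions satisfying QUE. Let $E$ be the set of points within $10/t$ of a sign change of $\phi$ on $\beta$. For suitable fixed $\chi$ and $m$ we have $\int_E|F|^2\gg1$.
\end{theorem}

A wave leaving $\ell$ returns to it through an operator
\[
\CF g(y)=t^{1/2}\int e^{it\Phi(x,y)}A(x,y)g(x)\,\mathrm dx,\qquad A\in C_c^\infty(\br^2),
\]
whose phase is real and smooth and satisfies
\begin{equation}\label{nonlin}
\Phi_{xy}\ne0,\qquad\partial_x\partial_y\log|\Phi_{xy}|\ne0\qquad\text{on }\supp A .
\end{equation}
Taking absolute values shows that $\CF$ is small between sets made of $o(t^{1/2})$ intervals of length $1/t$. For the linear phase $xy$, Dirac combs prevent any improvement. In Section 3 we go further under \eqref{nonlin}.

\begin{theorem}\label{up}
Assume \eqref{nonlin} and let $\alpha<\frac8{13}$. There is $\delta=\delta(\alpha)>0$ with the following property. Let $E$ be a union of at most $t^\alpha$ intervals of length $1/t$. Let $g,u$ be supported in $E$, with $\int_I|g|^2\le|I|$ and $\int_I|u|^2\le|I|$ for every interval $I$ of length $t^{-1/2}$. Then $\langle\CF g,u\rangle\ll t^{-\delta}$.
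\end{theorem}

The hypothesis at scale $t^{-1/2}$ is not supplied by QUE, which concerns fixed scales. We obtain it from the Hecke operators in Section 4.

\begin{theorem}\label{hecke}
Let $\phi$ be a Hecke--Maass form on a compact congruence surface, and $\ell$ any fixed geodesic. For each $\kappa>0$ there is $\delta>0$ such that $\int_U|F|^2\ll t^{-\delta}$ whenever $U$ is a union of intervals of length $t^{-1/2}$ with $|U|\ll t^{-\kappa}$.
\end{theorem}

In Section 5 the last two theorems are combined to reach the scale of the wavelength.

\begin{theorem}\label{noncon}
Let $\phi$ and $\ell$ be as in Theorem \ref{hecke} and let $\alpha<\frac8{13}$. Then $\int_E|F|^2\to0$ as $t\to\infty$, uniformly over unions $E$ of at most $t^\alpha$ intervals of length $1/t$.
\end{theorem}

Since QUE is known for Hecke--Maass forms (\cite{Li}, and \cite{SS} over number fields), our main result follows.

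\begin{theorem}\label{main}
Let $\bX$ be a compact congruence surface, arising from a quaternion algebra over any totally real field, with a reflection $\sigma$. For $\sigma$-even Hecke--Maass forms $\phi$ and any $\eps>0$, we have as $\lambda\to\infty$
\[
N_{\rm in}(\phi)\gg\lambda^{\frac4{13}-\eps},
\]
with an implied constant depending on $\eps$, $\bX$ and $\sigma$. The same bound holds for the number of sign changes of $\phi$ on any fixed segment of $\Sigma$.
\end{theorem}

\begin{remark}\label{rem}\

\noindent(a). The expected order of $N_{\rm in}(\phi)$ is that of the upper bound $\lambda^{1/2}$ (see \cite{TZ,GRS2}), and we do not reach it. The lower bound $\lambda^{1/2-\eps}$ would follow from Theorem \ref{noncon} for all $\alpha<1$.

\noindent(b). Apart from QUE, compactness and arithmetic are needed only for Theorem \ref{hecke}. Without it the argument gives $\gg\lambda^{1/4}$ sign changes on each segment of $\Sigma$, for any even QUE sequence on any surface of finite area (see Section 5.2).
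\end{remark}

We close with the other work on this problem. Jang and Jung \cite{JJ} proved unconditionally that the number of nodal domains tends to infinity, without a rate. For the modular surface, Zenz \cite{Ze} has recently obtained $\lambda^{1/12-\eps}$ unconditionally, while Ki \cite{Ki} and Kelmer, Kontorovich and Lutsko \cite{KKL} obtain $\lambda^{1/2-\eps}$ under conjectural restriction bounds. Theorem \ref{mass} is a variant of the correlation argument of \cite{JJ,JY,Ze}; Zenz concludes with the sup-norm bound of \cite{IS} where we use Theorem \ref{noncon}. An uncertainty principle under \eqref{nonlin} was proved by Cohen and Dyatlov \cite{CD}. It has different hypotheses on the sets and passes the threshold $t^{1/2}$ by a small inexplicit power.

\section{Soft restriction bounds and sign changes}

\subsection{A Rellich identity}
Part (b) of the next lemma is a case of the theorem of Christianson, Toth and Zelditch \cite{CTZ}. We include the short proof, which also gives (a).

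\begin{lemma}\label{rellich}
{\rm (a)} For smooth $\Psi$ on $\bX$,
\[
\|m(D/t)(\chi\Psi|_\ell)\|_2\ll\|\Psi\|_2+t^{-1}\|(\Delta-t^2)\Psi\|_2 .
\]
In particular $\|F\|_2\ll1$.

{\rm (b)} Let $\phi$ run through a QUE sequence, even across $\ell$. If $q(\xi)=(1-\xi^2)a(\xi)$, where $a$ and all its derivatives are bounded, then
\[
\langle q(D/t)(\chi f),\chi f\rangle\to\frac{2\|\chi\|_2^2}{\pi\operatorname{Area}(\bX)}\int_{-1}^1\frac{q(\xi)\,\mathrm d\xi}{\sqrt{1-\xi^2}} .
\]
\end{lemma}

\begin{proof}
In Fermi coordinates the metric is $\cosh^2y\,\mathrm dx^2+\mathrm dy^2$. Let $v(n,y)$ be the unitary Fourier transform in $x$ of $\chi(x)\Psi(x,y)$. Then
\[
v_{yy}+\tanh y\,v_y+(t^2-n^2\cosh^{-2}y)v=\hat e,\qquad e=\chi(t^2-\Delta)\Psi+\cosh^{-2}y\,[\partial_x^2,\chi]\Psi .
\]
So the $y$-derivative of $\mathcal E=|v_y|^2+(t^2-n^2\cosh^{-2}y)|v|^2$ is $O(|v_y|^2+n^2|v|^2+|\hat e|^2)$. Put $\mathcal G(y)=t^{-2}\int a(n/t)\mathcal E\,\mathrm dn$. If $\omega\ge0$ is a smooth function of integral one supported in $(0,\delta)$, $\delta\le1$, then
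\begin{equation}\label{G}
\mathcal G(0)-\int\mathcal G\omega\,\mathrm dy\ll t^{-2}\iint_{\supp\chi\times[0,\delta]}\big(|\Psi|^2+|\nabla\Psi|^2+|(\Delta-t^2)\Psi|^2\big).
\end{equation}
For (a) take $\delta=1$ and $a=m^2/(1-\xi^2)$. Then $\mathcal G(0)\ge\|m(D/t)(\chi\Psi|_\ell)\|_2^2$, and it remains to use $\|\nabla\Psi\|_2^2\le t^2\|\Psi\|_2^2+\|\Psi\|_2\|(\Delta-t^2)\Psi\|_2$.

For (b) take $\Psi=\phi$. As $v_y(n,0)=0$, the quantity in question is $\mathcal G(0)$. By QUE the right side of \eqref{G} is $O(\delta)+o(1)$, and
\[
\int\mathcal G\omega\,\mathrm dy\to\frac{\|\chi\|_2^2}{2\pi\operatorname{Area}(\bX)}\int\!\!\int_0^{2\pi}a(\cosh y\cos\theta)\,2\sin^2\theta\,\mathrm d\theta\,\omega(y)\,\mathrm dy .
\]
Now let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{mass}}
Take $\chi\ne0$ supported in the interior of $\beta$, and put
\[
F_0(x)=(\chi f)\Big(x-\frac\pi{2t}\Big)+(\chi f)\Big(x+\frac\pi{2t}\Big)=2\cos\Big(\frac{\pi D}{2t}\Big)(\chi f)(x).
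\]
Apply Lemma \ref{rellich}(b) with $q=4\cos^2(\pi\xi/2)\cos2\pi\xi$. It shows that $\int F_0(x)F_0(x+2\pi/t)\,\mathrm dx$ tends to a positive multiple of
\[
J_0(\pi)+2J_0(2\pi)+J_0(3\pi)=-0.044\ldots<0 .
\]
The integrand is negative only if $f$ changes sign on $\beta$ between $x-\frac\pi{2t}$ and $x+\frac{5\pi}{2t}$, and then $x$ and $x+2\pi/t$ both lie in $E$. Hence $\int_E|F_0|^2\gg1$. Finally let $m=2\omega(\xi)\cos(\pi\xi/2)$, where $\omega\in C_c^\infty(-1,1)$ is even, $0\le\omega\le1$, and $\omega=1$ on $[-1+\eta,1-\eta]$. By Lemma \ref{rellich}(b), $\lim\|F_0-F\|_2$ tends to zero with $\eta$, so a small fixed $\eta$ will do. \qed

\section{An uncertainty principle for nonlinear phases}

A quantity is \emph{negligible} if it is smaller than every negative power of the large parameter.

\subsection{A weighted estimate}
We use the decoupling theorem of Bourgain and Demeter \cite{BD}. Divide a unit arc of the parabola into $K$ equal parts, and let $f_i$ have Fourier support within $O(K^{-2})$ of the $i$-th part. Then for every $\eta>0$
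\begin{equation}\label{BD}
\Big\|\sum f_i\Big\|_{L^6(\br^2)}^6\ll_\eta K^\eta\Big(\sum\|f_i\|^2_{L^6(\br^2)}\Big)^3 .
\end{equation}

\begin{proposition}\label{weighted}
Let $A\in C_c^\infty(\br^2\times\br)$, and let $p(z,y)$ be a smooth real phase with $\det(\nabla_zp_y,\nabla_zp_{yy})\ne0$ on $\supp A$. For $|b|\le1$ put
\[
B(z)=\int e^{iRp(z,y)}A(z,y)b(y)\,\mathrm dy .
\]
Then for every $w\ge0$ and $\eps>0$,
\[
\int|B|^2w\ll R^{-\frac23+\eps}\Big(\|w\|_\infty\|w\|_1\sup_Q\int_Qw\Big)^{1/3},
\]
where $Q$ runs over squares of side $R^{-1/2}$. The constant is uniform under small smooth perturbations of $p$ and $A$.
\end{proposition}

The main step, \eqref{refined} below, is a form of the refined decoupling of \cite{GIOW}. See \cite{ILX} for variable coefficients, \cite{CLPY} for weighted formulations, and \cite{CIW} for its use in weighted $L^2$ estimates.

\begin{proof}
We may assume that $A$ is supported in $Z\times J$, with $Z$ a small disc and $J$ a short dyadic interval. Then for $y,y'\in J$ the map
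\begin{equation}\label{diffeo}
z\mapsto\Big(p_y(z,y),\ \int_0^1p_{yy}(z,y+s(y'-y))\,\mathrm ds\Big)
\end{equation}
is a bi-Lipschitz diffeomorphism of $2Z$ onto its image, with uniform bounds. Integrals in $z$ are over $2Z$.

Let $K\asymp R^\eta$ be a power of two, with $\eta$ small, and choose $r=K^{-n}$ with $K\le rR^{1/2}<K^2$. For a dyadic interval $\tau\subset J$ with centre $y_\tau$, let $b_\tau=b1_\tau$ and let $B_\tau$ be the corresponding part of $B$. The dyadic intervals of length $r$ are denoted by $\theta$. Define
\[
S_\theta(z)=R^{-2}+\frac1{Rr}\int|\hat b_\theta(v)|^2\Big(1+\frac{|v+Rp_y(z,y_\theta)|}{Rr}\Big)^{-2}\mathrm dv,\qquad S_\tau=\sum_{\theta\subset\tau}S_\theta,\qquad S=S_J .
\]
In $B_\theta$, insert a smooth cutoff to $2\theta$, expand $b_\theta$ as a Fourier integral and integrate by parts twice in $y$. By Cauchy's inequality,
\begin{equation}\label{bottom}
|B_\theta|^2\ll(Rr^2)^2S_\theta\le K^8S_\theta .
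\end{equation}
Since $\|b_\theta\|_2^2\le r$, the change of variables \eqref{diffeo} gives
\[
\int S_\theta\ll\frac rR,\qquad\int S_\theta S_{\theta'}\ll\frac{r^2R^{-2}}{r+|y_\theta-y_{\theta'}|}.
\]
Summing, as in C\'ordoba's argument \cite{Co}, we get
\begin{equation}\label{cordoba}
\int S\ll R^{-1},\qquad\int S^2\ll R^{-2}\log R .
\end{equation}

Let $\tau$ have length $\rho=K^{-j}$ with $3\le j<n$, and let $\tau'$ run over its $K$ subintervals of length $\rho/K$. We claim that, up to a negligible error,
\begin{equation}\label{step}
\int|B_\tau|^6S_\tau^{-2}\ll_\eta K^\eta\sum_{\tau'}\int|B_{\tau'}|^6S_{\tau'}^{-2}.
\end{equation}
Use the coordinates $z_1'=R\rho\,p_y(z,y_\tau)$, $z_2'=\frac12R\rho^2p_{yy}(z,y_\tau)$, whose Jacobian is comparable to a constant. Write $1=\sum\chi_\square^6$, with $\chi_\square$ smooth and adapted to squares $\square$ of side $K^3$ in the $z'$-plane. With $y=y_\tau+\rho s$,
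\[
Rp(z,y)=Rp(z,y_\tau)+z_1's+z_2's^2+R\rho^3\tilde p(z,s),
\]
where $\tilde p$ has bounded derivatives. Each $z'$-derivative of a smooth function of $z$ gains a factor $(R\rho^2)^{-1}\le K^{-4}$, and $\rho\le K^{-3}$. So the $k$-th $z'$-derivatives of $\chi_\square Ae^{iR\rho^3\tilde p}$ are $O(K^{-3k})$. It follows that $e^{-iRp(z,y_\tau)}\chi_\square B_{\tau'}$ has, up to a negligible error in $L^6$, Fourier support within $K^{-2}$ of the arc $\{(s,s^2):y\in\tau'\}$.

For $\theta\subset\tau$, the function $Rp_y(z,y_\theta)$ varies on $\square$ by $O(K^3/\rho)=O(Rr)$. Hence $S_{\tau'}$ is comparable on $\square$ to a constant $c_{\tau'}$. By \eqref{BD} and H\"older's inequality, again up to a negligible error,
\[
\|\chi_\square B_\tau\|_6^6\ll K^\eta\Big(\sum c_{\tau'}\Big)^2\sum c_{\tau'}^{-2}\|\chi_\square B_{\tau'}\|_6^6 .
\]
Dividing by $(\sum c_{\tau'})^2$ and summing over $\square$ proves \eqref{step}.

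Split $J$ into intervals of length $K^{-3}$, at a cost of $K^{15}$. Apply \eqref{step} fewer than $1/\eta$ times, and finish with \eqref{bottom} and \eqref{cordoba}. The result is
\begin{equation}\label{refined}
\int|B|^6S^{-2}\ll_\eta R^{-1+40\eta}.
\end{equation}
By H\"older's inequality,
\[
\int|B|^2w\le\Big(\int|B|^6S^{-2}\Big)^{1/3}\|w\|_\infty^{1/3}\Big(\int_ZSw\Big)^{2/3}.
\]
Finally $S$ is comparable to a constant on each square $Q$ of a grid of side $R^{-1/2}$, so
\[
\Big(\int_ZSw\Big)^2\ll R\int S^2\cdot\sum_Q\Big(\int_Qw\Big)^2\ll\frac{\log R}R\,\|w\|_1\sup_Q\int_Qw .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{up}}
We may suppose that $\alpha>\frac12$. Apply a partition of unity to $A$, expand each piece in a Fourier series, and absorb the exponentials into $g$ and $u$. This reduces us to the case where $g$ and $u$ are supported in short intervals $I_1$ and $I_2$, and $A=1$ on $2I_1\times2I_2$. Since $\Phi_{xy}\ne0$, the operator $\CF$ is bounded on $L^2$ uniformly in $t$ \cite{Ho}. Enlarge $E$ to a union of dyadic intervals of length $\asymp1/t$, keeping $|E|\ll t^{\alpha-1}$.

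\subsubsection{The choice of scale}
Fix a small $\eta>0$ and put $\kappa=\eta^2$. Let $R_j=R_0K^j$, where $R_0\asymp t^{1/2}$ and $K\asymp t^\eta$ are powers of two. A dyadic interval $I$ of length $1/R_j$ is of \emph{generation} $j$, and is \emph{heavy} if
\[
|E\cap I|\ge t^{\alpha-1+(j+1)\kappa}|I| .
\]
Let $n$ be the least index with $R_n\ge t^{\alpha+\eta}$. Then $(n+1)\kappa\le\eta/2$, so every interval of generation $n$ which meets $E$ is heavy. Thus $E=E_0\cup\dots\cup E_n$, where $E_j$ consists of the points whose first heavy interval has generation $j$. Let $V_j$ be the union of these intervals.

As $|V_0|\ll t^{-\kappa}$, the parts of $g$ and $u$ on $E_0$ have norm $O(t^{-\kappa/2})$. The hypotheses are symmetric in $x$ and $y$. So it suffices to treat $g$ supported in $E_i$ and $u$ supported in $E_j$, with $i\ge j\ge1$. Both $E_i$ and $V_j$ avoid the heavy intervals of generation $j-1$. This has two consequences:
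\begin{gather}
|V_j\cap I|\le t^{-\kappa}|I|\quad\text{for $I$ of generation }j-1,\label{porous}\\
|E_i\cap I|\ll\mu|I|\quad\text{for all intervals with }|I|\gg1/R_j,\qquad\mu:=t^{\alpha-1+2\eta}.\label{frostman}
\end{gather}

\subsubsection{A test function}
Take a Schwartz function $k\ge0$ with $k\ge1$ on $[-1,1]$ and $\hat k$ compactly supported. Let $b$ be the convolution of $1_{V_j}$ with $R_jk(R_j\,\cdot)$, so that $1_{V_j}\le b\ll1$. By a smooth frequency cutoff write $b=b_0+b_1$, where $b_1$ has its frequencies in $R_{j-1}\le|v|\ll R_j$ and $b_0$ is an average of $b$ at scale $1/R_{j-1}$. By \eqref{porous}, $b_0\ll t^{-\kappa}$. If $\omega\ge1_{I_2}$ is smooth and supported in $2I_2$, then
\begin{equation}\label{quad}
|\langle\CF g,u\rangle|^2\ll\int b\,\omega|\CF g|^2\ll t^{-\kappa}+t\iint|B(x,x')g(x)g(x')|\,\mathrm dx\,\mathrm dx',
\end{equation}
where
\[
B(x,x')=\int e^{it(\Phi(x,y)-\Phi(x',y))}\omega(y)b_1(y)\,\mathrm dy .
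\]
The $y$-derivative of the phase has size $\asymp t|x-x'|$, and the higher derivatives are no larger. So $B$ is negligible unless $R_{j-1}\ll t|x-x'|\ll R_j$. Divide this range into $O(\log t)$ ranges $a\le|x-x'|\le2a$, and put $R=ta$. We have $t^{1/2}\ll R\ll t^{\alpha+2\eta}$.

The hypothesis on $g$ gives $\iint_{|x-x'|\le2a}|g(x)g(x')|^2\ll a$. Put $z=(x,(x-x')/a)$ and
\[
X=\{z:\ 1\le|z_2|\le2,\ z_1\in E_i\cap I_1,\ z_1-az_2\in E_i\}.
\]
By Cauchy's inequality, the contribution $\mathcal C$ of one range to \eqref{quad} satisfies
\begin{equation}\label{C}
\mathcal C^2\ll R^2\int_X|B|^2\,\mathrm dz .
\end{equation}

\subsubsection{Application of the weighted estimate}
In these variables $B$ has the phase $Rp(z,y)$, where $p=a^{-1}(\Phi(z_1,y)-\Phi(z_1-az_2,y))$. As $a\to0$ this tends smoothly to $z_2\Phi_x(z_1,y)$, for which
\[
\det(\nabla_zp_y,\nabla_zp_{yy})=-z_2\,\Phi_{xy}^2\,\partial_x\partial_y\log|\Phi_{xy}|\ne0 .
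\]
So Proposition \ref{weighted} applies near $X$, both to $B$ and to $B'=R^{-1}\partial_{z_1}B$. Sobolev's inequality on intervals of length $1/R$ in $z_1$ gives
\[
\int_X|B|^2\ll\int(|B|^2+|B'|^2)w,\qquad w(z)=R\int_{|s|\le1/R}1_X(z_1+s,z_2)\,\mathrm ds .
\]
We have $aR^{-1/2}\le1/R\ll a$, because $t^{1/2}\ll R\le t^{2/3}$. Therefore \eqref{frostman} gives
\[
\|w\|_\infty\ll\mu,\qquad\|w\|_1\ll\mu^2,\qquad\int_Qw\ll\mu R^{-1/2}\cdot\frac\mu{aR}=\mu^2tR^{-5/2}.
\]
Inserting these in \eqref{C},
\[
\mathcal C^6\ll R^{4+\eta}\cdot\mu^5tR^{-5/2}\ll t^{\frac{13}2\alpha-4+14\eta}.
\]
The exponent is negative for small $\eta$, since $\alpha<\frac8{13}$. \qed

\section{Non-concentration and the Hecke operators}

The modulus of a Hecke eigenfunction is a subsolution for the Hecke operators; this is the source of the recurrence used in \cite{BL,Li}. We shall see that an average of these operators is small outside a few eigenspaces of the Casimir operator, and that none of those eigenspaces can concentrate on the geodesics crossing a small subset of $\ell$.

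\subsection{The group action}
Let $G=\operatorname{PSL}_2(\br)$ and $Y=\Gamma\backslash G$. Put
\[
\mathsf A=\tfrac12\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right),\quad\mathsf P=\tfrac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right),\quad\mathsf W=\tfrac12\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right),\quad a_x=e^{x\mathsf A},\quad k_\theta=e^{\theta\mathsf W}.
\]
The Casimir operator is $\Omega=\mathsf A^2+\mathsf P^2-\mathsf W^2$. For $\sin\theta\ne0$ we use the coordinates $a_xk_\theta a_s$. They describe the point at time $s$ on the geodesic which crosses $\ell$ at $x$ with angle $\theta$. The bi-invariant metric is $\mathrm dx^2+2\cos\theta\,\mathrm dx\,\mathrm ds+\mathrm ds^2-\mathrm d\theta^2$. Hence Haar measure is $|\sin\theta|\,\mathrm dx\,\mathrm d\theta\,\mathrm ds$, and
\begin{equation}\label{casimir}
\sin^2\theta\ \Omega=\partial_x^2-(\sin\theta\,\partial_\theta)^2+\partial_s^2-2\cos\theta\,\partial_x\partial_s .
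\end{equation}
Below, $\Theta$ is a fixed finite union of closed intervals on which $\sin\theta\ne0$, and $\omega\ge0$ is a fixed nonzero element of $C_c^\infty(-1,1)$.

\begin{lemma}\label{ode}
Let $\Xi\in C^\infty(Y)$ satisfy $\Omega\Xi=\mu\Xi$ with $\mu\in\br$, and put $u(x,\theta)=\int\Xi(a_xk_\theta a_s)\omega(s)\,\mathrm ds$. Uniformly in $\mu$ and for bounded $x$,
\[
\|\partial_xu(x,\cdot)\|_{L^2(\Theta)}\ll\|\Xi\|_{H^1(Y)} .
\]
\end{lemma}

\begin{proof}
Let $v$ be the product of $u$ with a compactly supported cutoff which equals one on the region in question. The operator $\mathcal L=-(\sin\theta\,\partial_\theta)^2-\mu\sin^2\theta$ is self-adjoint on $L^2(\mathrm d\theta/|\sin\theta|)$. By \eqref{casimir} and integration by parts in $s$, we have $v_{xx}+\mathcal Lv=e$ with $\|e\|_2\ll\|\Xi\|_{H^1}$. Now diagonalize $\mathcal L$. For $c\ge0$, a compactly supported solution of $v''\pm c^2v=e$ satisfies, according to the sign,
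\[
v'(x)=\int_{-\infty}^x\cos(c(x-y))e(y)\,\mathrm dy\quad\text{or}\quad v'(x)=\frac12\int\operatorname{sgn}(x-y)\exp(-c|x-y|)e(y)\,\mathrm dy .
\]
Both kernels are bounded by one, so $\|v_x(x,\cdot)\|\le\int\|e(y,\cdot)\|\,\mathrm dy$.
\end{proof}

\subsection{An average of Hecke operators}
Let $\bF$ be the totally real field over which the quaternion algebra is defined. After passing to a finite cover, $Y$ is a connected component of the adelic quotient of principal level $\fn$, where $\fn$ is divisible by the ramified primes. Fix a narrow ray class group $\operatorname{Cl}$ of $\bF$ whose modulus is a high power of $\fn$. Every quadratic character unramified outside $\fn\infty$ then factors through $\operatorname{Cl}$.

For $\fp\nmid\fn$ with uniformizer $\varpi$, let $S_\fp$ be $(N\fp)^{-1}$ times the sum of the identity and the double coset operator of $\operatorname{diag}(\varpi,\varpi^{-1})$. It acts on functions on $Y$. If $\fp$ is trivial in $\operatorname{Cl}$, the usual normalized operator $T_\fp$ also acts, and $T_\fp^2=1+S_\fp$. These operators are self-adjoint, commute with $G$, and have nonnegative coefficients.

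For large $L$ choose a set $P$ of $\asymp L/\log L$ primes with $L<N\fp\le2L$, having \emph{the same number in each class of} $\operatorname{Cl}$. Let $P_0\subset P$ be those in the trivial class, and define
\[
\CA=\frac1{|P|}\Big(\sum_{\fp\in P_0}T_\fp+\sum_{\fp\in P}S_\fp\Big),\qquad\text{so that }\|\CA\|\ll L .
\]
Let $\Psi$ be a function on $Y$ with values in a Hilbert space, with $T_\fp\Psi=\lambda(\fp)\Psi$ for all $\fp$ in the trivial class. We call such a $\Psi$ a Hecke eigenfunction. As in the amplifier of \cite{IS} we have $|\lambda(\fp)|+|\lambda(\fp)^2-1|\ge1$. So the triangle inequality gives the pointwise bound
\begin{equation}\label{sub}
|\Psi|\le|\operatorname{Cl}|\cdot\CA|\Psi| .
\end{equation}

We use the large sieve of Thorner and Zaman \cite{ThZ} in the following weak form. For each $n$ there is $C$ such that
\begin{equation}\label{sieve}
\sum_\Pi\Big|\sum_{N\mathfrak a\le M}c(\mathfrak a)\lambda_\Pi(\mathfrak a)\Big|^2\ll_\eps(MQ)^\eps(M+Q^C)\sum|c(\mathfrak a)|^2 .
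\end{equation}
Here $\Pi$ runs over the cuspidal representations of $\operatorname{GL}_n/\bF$ with central character of finite order and analytic conductor at most $Q$, and $\mathfrak a$ is prime to the conductor of $\Pi$. The next argument goes back to Linnik; compare \cite{DK}.

\begin{lemma}\label{few}
For each $\kappa>0$ there is $\delta_1>0$ such that the following holds when $L=t^\gamma$, for any fixed $0<\gamma\le1$. There is a set $\CZ$ of $O(t^{\kappa/4})$ real numbers such that $\CA$ has norm at most $2L^{-\delta_1}$ on each eigenspace of $\Omega$ in $L^2(Y)$ with eigenvalue in $[-t^3,t^3]\setminus\CZ$.
\end{lemma}

\begin{proof}
Put $0$ in $\CZ$, which accounts for the constants. By the Jacquet--Langlands correspondence, the rest of the joint spectrum of $\CA$ and $\Omega$ in this range comes from cuspidal representations $\pi$ of $\operatorname{GL}_2/\bF$. These are unramified outside $\fn\infty$ and have analytic conductor $t^{O(1)}$. The eigenvalues of $T_\fp$ and $S_\fp$ are $\lambda_\pi(\fp)$ and $\lambda_{\Ad\pi}(\fp)$.

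By \cite{GJ}, $\Ad\pi$ is an isobaric sum of nontrivial quadratic characters and at most one cuspidal representation of $\operatorname{GL}_2$ or $\operatorname{GL}_3$. The quadratic characters sum to zero over $P$. So if the eigenvalue of $\CA$ exceeds $2L^{-\delta_1}$ in modulus, then
\begin{equation}\label{large}
\Big|\sum_{\fp\in P'}\lambda_\Pi(\fp)\Big|\ge L^{1-2\delta_1},
\end{equation}
where either $\Pi=\pi$ and $P'=P_0$, or $\Pi$ is that constituent of $\Ad\pi$ and $P'=P$. In both cases $\Pi$ has analytic conductor at most $Q=t^{O(1)}$, and its archimedean parameters determine the Casimir eigenvalue of $\pi$. It remains to count the $\Pi$ satisfying \eqref{large}.

Let $p_j=\sum_{\fp\in P'}\lambda_\Pi(\fp)^j$. The bound $|\lambda_\Pi(\fp)|\le3(N\fp)^{2/5}$ of \cite{LRS} gives $p_j\ll L^{9j/10}$ for $j\ge2$, and this is $o(|p_1|^j)$ if $\delta_1<\frac1{20}$. By Newton's identities, for fixed $l$ the sum of $\lambda_\Pi(\mathfrak a)$ over products $\mathfrak a$ of $l$ distinct primes of $P'$ equals $(1+o(1))p_1^l/l!$. Take the least $l$ with $L^l\ge Q^C$. Then \eqref{sieve} bounds the number of $\Pi$ by $O(t^\eps L^{4\delta_1l})$. Since $L^l\le tQ^C$, this is $O(t^{\kappa/4})$ when $\delta_1$ is small in terms of $\kappa$.
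\end{proof}

\subsection{Geodesics through a small set}

\begin{proposition}\label{columns}
For each $0<\kappa<1$ there is $\delta>0$ such that the following holds. Let $\Psi$ be a Hecke eigenfunction with $\|\Psi\|_{L^2(Y)}\ll1$. Let $U$ be a union of dyadic intervals of length $\asymp t^{-1/2}$ with $|U|\ll t^{-\kappa}$. Then
\[
\int_U\int_\Theta\int_{-1}^1|\Psi(a_xk_\theta a_s)|^2\,\mathrm ds\,\mathrm d\theta\,\mathrm dx\ll t^{-\delta}.
\]
\end{proposition}

\begin{proof}
\emph{The choice of scale.} Put $\eta=\kappa/100$ and $\kappa'=\kappa\eta/2$, and let $K\asymp t^\eta$ be a power of two. For $x\in U$ take the least $j\ge0$ such that $U$ has density at least $t^{-\kappa/2+j\kappa'}$ in the dyadic interval of length $K^{-j}$ containing $x$. Then $1\le j\le1/\eta$ and $K^{-j}\gg t^{-1/2-\eta}$. It suffices to fix $j$ and to replace $U$ by the union $V$ of the intervals so obtained. They have length $r=K^{-j}$, and
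\begin{equation}\label{V}
|V|\ll t^{-\kappa/2},\qquad|V\cap I|\le t^{-\kappa'}|I|\quad\text{for dyadic $I$ of length }Kr .
\end{equation}

\emph{Positivity.} Divide $V\times\Theta$ into cells $c$ with sides $\asymp r$. Let $M_c$ be the integral of $|\Psi|^2$ over $c\times[-1,1]$. We must bound $M=\sum M_c$. Let
\[
\mathcal B=\{a_sb:\ |s|\le2,\ \operatorname{dist}(b,1)\le Cr\},\qquad h(g)^2=\frac1{\operatorname{vol}\mathcal B}\int_{\mathcal B}|\Psi(gb)|^2\,\mathrm db .
\]
Then $\operatorname{vol}\mathcal B\asymp r^2$ and $\|h\|_2\ll1$. Since $h$ is the norm of the Hecke eigenfunction $g\mapsto\Psi(g\,\cdot)|_{\mathcal B}$, we have $h\ll\CA h$ by \eqref{sub}. If $C$ is large, then $g^{-1}g'\in\mathcal B$ for all $g,g'\in2c\times[-1,1]$. So $h\gg r^{-1}M_c^{1/2}$ on that set.

Choose smooth bumps $\beta_c\ge1_c$ adapted to $2c$, and put
\[
H_0(x,\theta)=r^{-1}\sum_cM_c^{1/2}\beta_c(x,\theta),\qquad\|H_0\|_2^2\asymp M .
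\]
Let $H\in C^\infty(Y)$ be the sum of the $\Gamma$-translates of $H_0(x,\theta)\omega(s)$. Then
\begin{equation}\label{pos}
M\ll\langle H,h\rangle\ll\langle H,\CA h\rangle\ll\|\CA H\|_2 .
\end{equation}

\emph{The spectral decomposition.} The elliptic operator $\mathcal D=1-\mathsf A^2-\mathsf P^2-\mathsf W^2$ commutes with $\Omega$ and $\CA$, and $\pm\Omega\le\mathcal D$. Since $\|\mathcal D^kH\|_2\ll_kr^{-2k}M^{1/2}$, the part of $H$ on which $\mathcal D>(K/r)^2$ has norm $O(t^{-100}M^{1/2})$. Take $L=t^{\kappa'/4}$ and $\CZ$ as in Lemma \ref{few}. Let $\mathcal P$ be the spectral projection defined by $\mathcal D\le(K/r)^2$ and $\Omega\in\CZ$. Then
\begin{equation}\label{split}
\|\CA H\|_2\ll L^{-\delta_1}M^{1/2}+L\|\mathcal PH\|_2 .
\end{equation}
Let $\Xi$ be a unit vector in the range of $\mathcal P$, and define $u$ from it as in Lemma \ref{ode}. Then $u$ is locally bounded in $L^2$. The lemma, applied to each of the $|\CZ|$ orthogonal components of $\Xi$, gives
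\[
\|\partial_xu(x,\cdot)\|_{L^2(\Theta')}\ll|\CZ|^{1/2}K/r,
\]
where $\Theta'$ is a slight enlargement of $\Theta$.

Write $H_0=H_2+\partial_xH_1$, where $H_2$ is the average of $H_0$ in $x$ over the dyadic intervals of length $Kr$, and $H_1$ vanishes at their endpoints. By \eqref{V} and Cauchy's inequality, $\|H_2\|_2\ll t^{-\kappa'/2}M^{1/2}$. Also $\|H_1\|_2\ll KrM^{1/2}$, and $H_1$ is supported over a set of $x$ of measure $O(K|V|)$. Integrating by parts in $x$,
\[
|\langle H,\Xi\rangle|=\Big|\iint(H_2\bar u-H_1\partial_x\bar u)|\sin\theta|\,\mathrm dx\,\mathrm d\theta\Big|\ll\big(t^{-\kappa'/2}+K^{5/2}|V|^{1/2}|\CZ|^{1/2}\big)M^{1/2}.
\]
The second term in the bracket is $O(t^{-\kappa/10})$. So $\|\mathcal PH\|_2\ll L^{-2}M^{1/2}$, and \eqref{pos} and \eqref{split} give $M\ll L^{-2\delta_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{hecke}}
We may assume that $\kappa<1$. We apply Proposition \ref{columns} to a microlocal lift of $\phi$. The representation generated by $\phi$ is the image of an isometry $\nu:L^2(\br)\to L^2(Y)$ from the line model, in which
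\[
\mathsf A=it-\tfrac12-b\partial_b,\qquad2\mathsf P=(b^2-1)\partial_b+(1-2it)b .
\]
Up to a constant, $\phi$ corresponds to $e_0=(1+b^2)^{-1/2+it}$. Fix a nonzero $w_0\ge0$ in $C_c^\infty(-\frac12,\frac12)$, and put $w(b)=t^{1/4}w_0(t^{1/2}b)$ and $\psi=\nu(w)$. Since $t^{1/4}\langle w,e_0\rangle\to\int w_0(b)e^{-ib^2}\mathrm db\ne0$, projection onto the spherical vector gives
\begin{equation}\label{lift}
f(x)=c_t\,t^{1/4}\int_0^{2\pi}\psi(a_xk_\theta)\,\mathrm d\theta,\qquad|c_t|\asymp1 .
\end{equation}
Let $Z_1=\mathsf A-it$ and $Z_2=t^{-1/2}\mathsf P$. Any fixed word $Z$ in these takes $w$ to a vector of the same shape, with $w_0$ replaced by a member of a bounded subset of $C_c^\infty$. Hence $\|Z\psi\|_2\ll1$, and $\|Z\psi\|_\infty\ll t^2$ by Sobolev's inequality. On functions evaluated at $a_xk_\theta$,
\begin{equation}\label{transport}
\partial_x-it\cos\theta=\cos\theta\,Z_1\pm t^{1/2}\sin\theta\,Z_2 .
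\end{equation}

Take a cutoff $\chi_U$ equal to one within $t^{-1/2}$ of $U$, with $k$-th derivatives $O(t^{k/2})$. We may take it supported in a set $U'$ of the kind allowed in Proposition \ref{columns}. On $U$, the function $F$ differs negligibly from $m(D/t)(\chi_U\chi f)$. Put $v_\theta(x)=\chi_U(x)\chi(x)\psi(a_xk_\theta)$, and choose $\Theta$ so that $\cos\theta$ stays away from $\supp m$ for $\theta\notin\Theta$. For such $\theta$ and $n/t\in\supp m$, repeated use of \eqref{transport} shows that $\hat v_\theta(n)$ is negligible. On $\Theta$ we have $|\sin\theta|\gg1$, so by Cauchy's inequality
\[
t^{1/2}\Big|\int_\Theta\hat v_\theta(n)\,\mathrm d\theta\Big|^2\ll\int_\Theta\Big(1+\frac{(n-t\cos\theta)^2}t\Big)|\hat v_\theta(n)|^2\,\mathrm d\theta .
\]
By \eqref{lift}, \eqref{transport} and Plancherel's theorem,
\[
\int_U|F|^2\ll t^{-1}+\int_{U'}\int_\Theta\big(|\psi|^2+|Z_1\psi|^2+|Z_2\psi|^2\big)(a_xk_\theta)\,\mathrm d\theta\,\mathrm dx .
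\]
For any smooth $\psi'$, Sobolev's inequality for $s\mapsto e^{-its}\psi'(ga_s)$ gives
\[
|\psi'(g)|^2\ll\int_{-1}^1(|\psi'|^2+|Z_1\psi'|^2)(ga_s)\,\mathrm ds .
\]
The theorem now follows from Proposition \ref{columns} with $\Psi=(Z\psi)_Z$, where $Z$ runs over the words of length at most two. \qed

\section{Returns to the geodesic and the nodal count}

\subsection{Proof of Theorem \ref{noncon}}
Let $\delta=\delta(\alpha)$ be as in Theorem \ref{up}, and put $\kappa=\delta/2$. Partition our bounded interval into intervals $I$ of length $t^{-1/2}$, and let $U$ be the union of those with $\int_I|F|^2>t^\kappa|I|$. Lemma \ref{rellich}(a) gives $|U|\ll t^{-\kappa}$, so $\int_U|F|^2\to0$ by Theorem \ref{hecke}. It remains to show that $g=1_{E\setminus U}F$ tends to zero in $L^2$. Note that $\|g\|_2^2=\langle f,\tilde g\rangle$, where $\tilde g=\chi\,m(D/t)g$.

\subsubsection{The pre-trace inequality}
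We propagate for a long fixed time, as in \cite{SZ}. Choose $d_0$ with $(1-\xi^2)\cosh d_0>2$ on $\supp m$. Let $\rho\ge0$ be an even Schwartz function with $\rho(0)=1$ and $\supp\hat\rho\subset[-1,1]$. For a large fixed integer $M$ put
\[
H(\tau)=\rho(\tau)\Big|\frac1M\sum_{j=1}^Me^{ij(d_0+1)\tau}\Big|^2=\frac{\rho(\tau)}M+H_1(\tau).
\]
Then $\hat H_1$ is smooth, compactly supported, and zero on $[-d_0,d_0]$. Let $\phi_j$ be an orthonormal eigenbasis containing $\phi$, with spectral parameters $t_j$. The function $h(\tau)=H(\tau-t)+H(\tau+t)$ is nonnegative on $\br$ and negligible at the imaginary $t_j$, and $h(t)\ge1$. Hence
\begin{equation}\label{pretrace}
\|g\|_2^4\le\sum_jh(t_j)|\langle\phi_j|_\ell,\tilde g\rangle|^2+O_M(t^{-1}).
\end{equation}
By Lemma \ref{rellich}(a) and duality, $\rho/M$ contributes $O(1/M)$ to this sum.

The contribution of $H_1$ is
\[
\sum_{\gamma\in\Gamma}\iint k(\Phi_\gamma(x,y))\,\overline{\tilde g(x)}\,\tilde g(y)\,\mathrm dx\,\mathrm dy,\qquad\Phi_\gamma(x,y)=\operatorname{dist}(ie^x,\gamma ie^y),
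\]
where $k$ is the inverse Selberg transform
\[
k(d)=c\int_d^\infty\frac{\partial_u(\hat H_1(u)\cos tu)}{\sqrt{\cosh u-\cosh d}}\,\mathrm du=t^{1/2}\sum_\pm e^{\pm itd}A_\pm(d)+O_M(t^{-1/2}).
\]
The main term comes from the endpoint $u=d$. The $A_\pm$ are smooth, independent of $t$, and compactly supported in $d\ge d_0$. Only $O_M(1)$ elements $\gamma$ contribute. Move the two multipliers $m(D/t)$ onto the kernel and expand the phase by Taylor's formula. Up to $O_M(t^{-1/2})$, we obtain $O_M(1)$ terms $\langle\CF g,g\rangle$ with phases $\pm\Phi$, $\Phi=\Phi_\gamma$, and amplitudes
\[
A_\pm(\Phi)\,\chi(x)\chi(y)\,m(\Phi_x)m(\Phi_y).
\]

\subsubsection{Nonlinearity of the distance}
We verify \eqref{nonlin} on the support of this amplitude. Let $s_1=(1-\Phi_x^2)^{1/2}$ and $s_2=(1-\Phi_y^2)^{1/2}$ be the sines of the angles which the segment from $ie^x$ to $\gamma ie^y$ makes with $\ell$ and $\gamma\ell$. By the choice of $d_0$ we have $s_1s_2\cosh\Phi>2$. The second variation formula gives
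\[
|\Phi_{xy}|=s_1s_2/\sinh\Phi\ne0 .
\]
By the law of sines, $s_1\sinh\Phi=\sinh\operatorname{dist}(\gamma ie^y,\ell)$ depends only on $y$. Likewise $s_2\sinh\Phi$ depends only on $x$. Therefore
\[
\partial_x\partial_y\log|\Phi_{xy}|=-3\,\partial_x\partial_y\log\sinh\Phi=\frac{3(\Phi_x\Phi_y\pm s_1s_2\cosh\Phi)}{\sinh^2\Phi}\ne0,
\]
because $|\Phi_x\Phi_y|\le1$.

So Theorem \ref{up} applies to $(2t^\kappa)^{-1/2}g$, and \eqref{pretrace} becomes
\[
\|g\|_2^4\le O(1/M)+O_M(t^{-\delta/2}+t^{-1/2}).
\]
Let $t\to\infty$ and then $M\to\infty$. \qed

\subsection{Proof of Theorem \ref{main}}
Fix a short geodesic segment $\beta\subset\Sigma$ and $\alpha<\frac8{13}$. Suppose that infinitely many even Hecke--Maass forms, with $\lambda\to\infty$, have at most $t^\alpha/20$ sign changes on $\beta$. They satisfy QUE, and the set $E$ of Theorem \ref{mass} is a union of at most $t^\alpha$ intervals of length $1/t$. Then $\int_E|F|^2\gg1$, contradicting Theorem \ref{noncon}. So for large $\lambda$ there are $\gg\lambda^{\alpha/2}$ sign changes on $\beta$, and \eqref{top} completes the proof. \qed

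\medskip
For Remark \ref{rem}(b), take $g=1_EF$ in Section 5.1, include the continuous spectrum in \eqref{pretrace}, and use the trivial bound $\langle\CF g,g\rangle\ll t^{1/2}|E|$. This gives $\int_E|F|^2\to0$ whenever $|E|=o(t^{-1/2})$, and Theorem \ref{mass} applies as before.

\begin{thebibliography}{GIOW}
\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).
\bibitem[CIW]{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024).
\bibitem[CLPY]{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.
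\bibitem[CTZ]{CTZ} H. Christianson, J. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013).
\bibitem[CD]{CD} A. Cohen and S. Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.
\bibitem[Co]{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).
\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\operatorname{GL}(2)$ and $\operatorname{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[GRS1]{GRS1} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem[GRS2]{GRS2} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms II}, Amer. J. Math. 139 (2017); arXiv:1510.02963.
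\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem[Ho]{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).
\bibitem[ILX]{ILX} A. Iosevich, B. Liu and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. 144 (2022).
\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem[JJ]{JJ} S. U. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).
\bibitem[JY]{JY} J. Jung and M. Young, \emph{Sign changes of the Eisenstein series on the critical line}, Int. Math. Res. Not. (2019).
\bibitem[KKL]{KKL} D. Kelmer, A. Kontorovich and C. Lutsko, \emph{Sign changes along geodesics of modular forms}, arXiv:2409.17248.
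\bibitem[Ki]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.
\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\operatorname{GL}(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999).
\bibitem[SS]{SS} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.
\bibitem[SZ]{SZ} C. Sogge and S. Zelditch, \emph{On eigenfunction restriction estimates and $L^4$-bounds for compact surfaces with nonpositive curvature}, in Advances in Analysis: the Legacy of Elias M. Stein, Princeton (2014).
\bibitem[ThZ]{ThZ} J. Thorner and A. Zaman, \emph{An unconditional $\operatorname{GL}_n$ large sieve}, Adv. Math. 378 (2021).
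\bibitem[TZ]{TZ} J. Toth and S. Zelditch, \emph{Counting nodal lines which touch the boundary of an analytic domain}, J. Differential Geom. 81 (2009).
\bibitem[Ze]{Ze} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.
\end{thebibliography}
\end{document}
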